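\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\widetilde{X}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Stab}{\mathrm{Stab}}

\begin{document}

\begin{center}
\large\bfseries There are hyperbolic cubical manifolds in every dimension
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We construct in every dimension a closed manifold which is a
non-positively curved cube complex and has hyperbolic fundamental
group. The construction starts from a circle and uses no arithmetic
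lattices. Joining such manifolds by bridges, we realise the N\"obeling
spaces as boundaries of cube complexes with cocompact group actions.
\end{abstract}

\section{Introduction}

Closed aspherical manifolds with Gromov hyperbolic fundamental group
are the topological counterparts of negatively curved manifolds. They
are plentiful in dimensions two and three, but in large dimensions
they are hard to find.

Let us recall where the known ones come from. Besides arithmetic
manifolds, there are the hybrids of Gromov and Piatetski-Shapiro
\cite{GPS}, the branched covers of Gromov and Thurston \cite{GT}, and
the strict hyperbolizations of Charney and Davis \cite{CD}. Each of
these takes an arithmetic lattice as input. So does every other
construction we know that works in all dimensions, including the
recent non-arithmetic hyperbolizing pieces of \cite{BRR}, which are
hybrids. Gromov \cite{Gr2} raised the question whether such input is
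unavoidable. For groups it is not, by the work of Januszkiewicz and
\'Swi\k{a}tkowski \cite{JS}, but their method does not produce
manifolds.

Cube complexes are the natural place to look for an elementary
construction, and Gromov \cite{Gr1} proposed to use branched covers of
cubical tori. Brady \cite{Br} carried out a construction of this kind
in dimension three, and reported Bestvina's result that it fails in
dimension five. Kropholler \cite[Theorem 5.1]{Kr} proved that it fails
in all dimensions greater than three. The other usual way to ensure
hyperbolicity is to forbid squares in vertex links, which is
impossible for manifolds of dimension at least five \cite{JS}.
Finally, the groups of many known manifolds do act on cube complexes
(see for example \cite{LR}), but these complexes are not known to be
manifolds. This leaves the following.

\begin{problem}
\label{problem}
Are there closed non-positively curved cubical manifolds with
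hyperbolic fundamental group in every dimension? Can closed aspherical
manifolds with hyperbolic fundamental group be constructed in every
dimension without arithmetic?
\end{problem}

Our main result answers both questions in the affirmative.

\begin{theorem}
\label{main}
For every $d\geq 1$ there is a closed $d$--manifold $M_d$ which is a
non-positively curved cube complex and has hyperbolic fundamental
group. Its vertex links are joins of $0$--spheres and octagons. The
manifold $M_1$ is a circle, and $M_{d+1}$ is glued from finitely many
copies of the product of an interval with a finite cover of $M_d$.
\end{theorem}

We do not claim that these manifolds carry negatively curved
Riemannian metrics, or that their groups have no arithmetic subgroups.
Since the links are PL spheres, \cite[Theorem 3b.2]{DJ} gives the
following.

\begin{cor}
For every $d\geq 1$ some hyperbolic group with boundary $S^{d-1}$ acts
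geometrically on a $\mathrm{CAT}(0)$ cube complex homeomorphic to
$\R^d$.
\end{cor}

Our second result builds on the theorem of Hensel and Przytycki \cite{HP}
that the boundary of the curve complex of the five-punctured sphere is
the N\"obeling curve, extended to all larger numbers of punctures by
Gabai \cite{G}. They cut a sphere along more and more walls, until
only one lamination survives in each nested sequence of cells. Then
they obtain universality by attracting paths to a closed grid lying
outside the space. Our induction loosely resembles the first step: we cut
along walls until no group element survives in a long sequence of
chambers. The second step can then be carried out in every dimension,
with the boundary spheres of our manifolds forming the grid.

\begin{defin}
The \emph{N\"obeling space} $N^{2n+1}_n$ is the set of points of
$\R^{2n+1}$ with at most $n$ rational coordinates.
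\end{defin}

\begin{theorem}
\label{nobeling}
For every $n\geq 1$ there is a hyperbolic group acting cocompactly on
a hyperbolic $\mathrm{CAT}(0)$ cube complex $Z$ such that $\partial Z$
is homeomorphic to $N^{2n+1}_n$. The vertex stabilisers are hyperbolic
fundamental groups of closed non-positively curved cubical
$(n+1)$--manifolds.
\end{theorem}

The pieces from which we build $M_{d+1}$ are double branched covers,
as in \cite{GT,Br}. What is new is the way they are assembled. In a
branched cover of a product, an element lying in two crossing walls
can bounce between two branch loci, and this creates a flat. We glue
the pieces along a random graph, in which no element ever returns.

\medskip
Section~\ref{s:criteria} lists the theorems that we quote. In
Section~\ref{s:standard} we introduce the complexes on which we run
the induction and choose their walls. The gluing graph is found in
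Section~\ref{s:patterns}. We prove Theorem~\ref{main} in
Section~\ref{s:proof} and Theorem~\ref{nobeling} in
Section~\ref{s:universality}.

\section{Criteria}
\label{s:criteria}

For the basic facts on $\mathrm{CAT}(0)$ spaces we refer to \cite{BH}.
We recognise hyperbolic groups using the following form of the
Bestvina--Feighn combination theorem.

\begin{theorem}[{\cite{BF}, \cite{Ka}}]
\label{combination}
Let $G$ be the fundamental group of a finite graph of hyperbolic
groups, with edge groups quasiconvex in the adjacent vertex groups.
Suppose that for some $k$ no nontrivial element fixes a segment of
length $k$ in the Bass--Serre tree. Then $G$ is hyperbolic.
\end{theorem}

Our finite covers come from the work of Agol and Haglund--Wise.

\begin{theorem}[{\cite{Ag}, \cite{HW}}]
\label{separable}
If the fundamental group of a compact non-positively curved cube
complex is hyperbolic, then its quasiconvex subgroups are separable.
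\end{theorem}

The remaining results are needed only in
Section~\ref{s:universality}. We write $LC^{n-1}$ for ``locally
$k$--connected for all $k<n$''. A space $\NN$ has the \emph{locally
finite $n$--discs property} if for any maps $f_i\colon I^n\to\NN$,
$i=1,2,\ldots$, and any open cover $\mathcal U$ of $\NN$, there are
maps $g_i\colon I^n\to\NN$ satisfying the following.
\begin{description}
\item[(Approximation)] For all $i$ and $z$, some member of $\mathcal
U$ contains both $f_i(z)$ and $g_i(z)$.
\item[(Local finiteness)] Each point of $\NN$ has a neighbourhood
meeting only finitely many of the sets $g_i(I^n)$.
\end{description}

\begin{theorem}[{\cite[Corollary 2.6]{HP}, based on \cite{N}}]
\label{characterisation}
An $n$--dimensional Polish space which is $(n-1)$--connected and
$LC^{n-1}$, and has the locally finite $n$--discs property, is
homeomorphic to $N^{2n+1}_n$.
\end{theorem}

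\begin{theorem}[{\cite[Proposition 2.5]{KR}, \cite[Theorem 3.2]{DT}}]
\label{quotient}
Let $q\colon A\to B$ be a surjective map of connected graphs which
sends edges to edges or vertices, and geodesics to reparametrised
geodesics. If $A$ is hyperbolic, then so is $B$. Moreover, $\partial
B$ is homeomorphic to the subspace of $\partial A$ formed by the
endpoints of the geodesic rays with unbounded image.
\end{theorem}

We also use two classical extension theorems (see \cite[Chapter
V]{Hu}). Let $Q$ be a compact metric space of dimension at most $n$,
let $Q_0\subset Q$ be closed, and let $Y$ be a compact $LC^{n-1}$
metric space.
\begin{description}
\item[(Extension)] If $Y$ is $(n-1)$--connected, then every map
$Q_0\to Y$ extends to $Q$.
\item[(Close extension)] For each $\eta>0$ there is $\eta'>0$ such
that any map $Q_0\to Y$ which is $\eta'$--close to the restriction of
a map $f\colon Q\to Y$ has an extension $\eta$--close to $f$.
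\end{description}

\section{Standard complexes and their walls}
\label{s:standard}

We prove both theorems by a single induction. A reader interested only
in Theorem~\ref{main} may assume that there are no bridges, and ignore
triples, exits and junctions.

\begin{defin}
Let $X$ be a compact connected cube complex in which some hyperplanes
are declared to be \emph{bridges}, and the others \emph{ordinary}. We
use the same words for the dual edges, for the corresponding vertices
of links, and for lifts to the universal cover $\X$. We say that $X$
is \emph{standard of dimension $d$} if each vertex link is a join of
factors of the following kinds, whose ranks add up to $d$.
\begin{enumerate}[(i)]
\item A \emph{pair} (rank $1$) consists of two ordinary vertices.
\item An \emph{octagon} (rank $2$) is a cycle of eight ordinary
vertices.
\item A \emph{triple} (rank $1$) consists of two ordinary vertices and
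one bridge.
\end{enumerate}
An oriented edge is an \emph{exit} if its initial germ belongs to a
triple. We say that $X$ is \emph{filling} if the edge paths in $\X$
without exits have uniformly bounded diameter.
\end{defin}

These links are flag, so $X$ is non-positively curved. The cubes with
only ordinary edges form a locally convex subcomplex, whose links are
joins of pairs and octagons. Its components are therefore closed
$d$--manifolds, which we call \emph{sheets}. In particular, a standard
complex without bridges is a closed manifold. Note also that a triple
consists of a bridge vertex and the two vertices not adjacent to it.

Our goal, until the end of Section~\ref{s:proof}, is the following.

\begin{prop}
\label{step}
Let $X$ be standard of dimension $d$, with hyperbolic fundamental
group.
\begin{enumerate}[(a)]
\item If $X$ has no bridges, then there is a standard complex $X'$ of
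dimension $d+1$ with hyperbolic fundamental group and no bridges.
\item If $X$ is filling, then there is a filling standard complex $X'$
of dimension $d+1$ with hyperbolic fundamental group.
\end{enumerate}
\end{prop}

We begin with two lemmas valid for any standard $X$.

\begin{lemma}
\label{switch}
\begin{enumerate}[(i)]
\item Let $h_1,h_2,h_3$ be the hyperplanes dual to a triple at a
vertex $v$ of $\X$, and let $W_i$ be the half-space of $h_i$ not
containing $v$. Then the $W_i$ are pairwise disjoint, and at each
vertex outside $W_1\cup W_2\cup W_3$ there is a triple dual to
$h_1,h_2,h_3$. In particular, every edge entering $W_i$ is an exit.
\item A combinatorial geodesic in $\X$ has at most $d$ consecutive
bridge edges.
\end{enumerate}
\end{lemma}

We call $\{h_1,h_2,h_3\}$ a \emph{switch}, and the $W_i$ its
\emph{wings}.

\begin{proof}
(i) Edges at $v$ which span no square are dual to disjoint
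hyperplanes, so the wings are disjoint. Any other edge $e$ at $v$
spans a square with each edge of the triple. The three parallel edges
at the other end of $e$ span no squares with each other, and one of
them is a bridge. Hence they form a triple. Since the vertices outside
the wings span a connected subcomplex, the assertion follows.

(ii) The bridge edges at a vertex lie in distinct triples, so they
span a cube. By induction, $k$ consecutive bridge edges of a geodesic
join opposite vertices of a $k$--cube.
\end{proof}

Let $X^\circ$ be obtained from $X$ by subdividing along all ordinary
hyperplanes, which thus become subcomplexes. The bridges of $X^\circ$
are the bridges of $X$.

\begin{lemma}
\label{subdivision}
The complex $X^\circ$ is standard of dimension $d$. If $X$ is filling,
then so is $X^\circ$.
\end{lemma}

\begin{proof}
A vertex $x$ of $X^\circ$ is the centre of a cube $c$ of $X$ with only
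ordinary edges. Its link is the join of the link of $c$ with one pair
for each midcube of $c$. The link of $c$ is obtained from a vertex
link of $X$ by deleting some factors and turning some octagons into
pairs. This proves the first assertion.

Let $\gamma$ be a path without exits from $x$ to $y$ in $\X^\circ$.
Choose vertices $u,v$ of the cubes of $\X$ centred at $x,y$. Let $h$
be a hyperplane of $\X$ which separates $u$ from $v$ and contains
neither $x$ nor $y$. Then $\gamma$ has an edge starting on the side of
$u$ and reaching or crossing $h$. If the edges of $\X$ crossing $h$
towards $v$ were exits, this edge would be an exit too. Hence, by
Lemma~\ref{switch}(i), a combinatorial geodesic from $u$ to $v$
contains at most $2d$ exits. So its length is bounded.
\end{proof}

We now fix $X$ as in Proposition~\ref{step} and put $G=\pi_1X$. All
distances are measured in the $\mathrm{CAT}(0)$ metric of $\X$. In
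case (b), for a vertex $x$ of $\X^\circ$, let $B_x$ be the smallest
convex subcomplex of $\X^\circ$ containing all paths without exits
that start at $x$. By Lemma~\ref{subdivision} it is finite, and up to
the action of $G$ there are finitely many such complexes.

We choose constants in the following order.
\begin{itemize}
\item Let $R_0>0$ bound the distance between parallel geodesic lines
in $\X$, which is possible by hyperbolicity. In case (b) we also
require that each $B_x$ lies in the $R_0$--ball about $x$.
\item Let $w$ be the maximal number of hyperplanes of $\X$ meeting a
ball of radius $R_0$.
\item Put $t=0$ in case (a) and $t=2w+1$ in case (b).
\item Let $R\geq 2R_0$ be such that any two points at distance $R$ are
strictly separated by more than $2(w+t)$ ordinary hyperplanes. This is
possible by Lemma~\ref{switch}(ii).
\end{itemize}

There is a finite index normal subgroup $G_0<G$ with the following
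property.
\begin{description}
\item[(Sparseness)] Distinct hyperplanes of $\X$ in the same
$G_0$--orbit are at distance greater than $R$.
\end{description}
Indeed, let $h$ be a hyperplane. The elements $g\notin\Stab(h)$ with
$d(h,gh)\leq R$ form finitely many double cosets of the quasiconvex
subgroup $\Stab(h)$. By Theorem~\ref{separable}, we can choose $G_0$
so that the subgroup $\Stab(h)G_0$ misses their representatives, and
hence the double cosets themselves. We do this for one $h$ in each
$G$--orbit.

\begin{defin}
A \emph{wall system} is a $G_0$--orbit $H$ of ordinary hyperplanes of
$\X$. Its \emph{chambers} are the closures of the components of
$\X\setminus\bigcup H$.
\end{defin}

There are finitely many wall systems. The chambers of $H$ are the
vertices of a tree, whose edges are the hyperplanes of $H$. We give
them signs $\pm$ so that adjacent chambers have opposite signs. Let
$G_1<G_0$ be the finite index subgroup preserving the signs for all
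wall systems, and put $M=\X^\circ/G_1$. The chambers of $H$ with sign
$\pm$ project to a subcomplex $M_H^\pm$ of $M$. We have $M=M_H^+\cup
M_H^-$, and $M_H^0=M_H^+\cap M_H^-$ is the image of $\bigcup H$.

\begin{lemma}
\label{counting}
Let $g\in G_1$ be nontrivial.
\begin{enumerate}[(i)]
\item The element $g$ stabilises at most $w$ hyperplanes of $\X$, and
at most one in each wall system.
\item For more than $2(w+t)$ wall systems, $g$ stabilises neither a
hyperplane nor a chamber.
\item In case (b), each $B_x$ meets at most $w$ hyperplanes of $\X$,
and at most one in each wall system.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an axis $\ell$ of $g$. A hyperplane stabilised by $g$ is convex,
so it contains an axis of $g$, which is parallel to $\ell$. Hence all
such hyperplanes meet the $R_0$--ball about a fixed point of $\ell$.
With (Sparseness) this gives (i), and (iii) follows in the same way.

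A segment of $\ell$ of length $R$ crosses more than $2(w+t)$ ordinary
hyperplanes. By (Sparseness) they belong to distinct wall systems. If
$h\in H$ is one of them, then $\ell$ crosses all $g^kh$, and it
crosses each hyperplane only once. So $\ell$ crosses infinitely many
hyperplanes of $H$, and $g$ has unbounded orbits in the tree of
chambers of $H$. This gives (ii).
\end{proof}

\section{Patterns}
\label{s:patterns}

This section is purely combinatorial. Fix a finite nonempty set of
\emph{types}.

\begin{defin}
A \emph{pattern} is a finite connected $4$--valent graph $\Theta$,
possibly with loops and multiple edges, in which each vertex has a
type. The four half-edges at each vertex are called \emph{ports}, and
are labelled by the elements $(i,j)$ of $\{0,1\}^2$.

We consider four partitions of $\{0,1\}^2$: the \emph{whole} partition
with one class, the partition $+$ according to $i$, the partition $-$
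according to $j$, and the \emph{discrete} partition. A \emph{probe}
$P$ assigns one of them to each type. The probe is \emph{subcritical}
if it assigns the discrete partition to more than twice as many types
as the whole partition.

The graph $\Theta(P)$ is obtained from $\Theta$ by splitting each
vertex into the classes of the partition assigned to its type. It has
the same edges as $\Theta$.
\end{defin}

\begin{prop}
\label{pattern}
There is a pattern $\Theta$ such that $\Theta(P)$ is a forest for
every subcritical probe $P$.
\end{prop}

We use the random graphs of Bollob\'as \cite{Bo}. Subcriticality is
the condition of Molloy and Reed \cite{MR} for $\Theta(P)$ to have
small components.

\begin{proof}
Let $p$ be the number of subcritical probes. Take the same large
number of vertices of each type, and let $N$ be the total number of
their ports. Form $\Theta$ by a uniformly random perfect matching of
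the ports. We ignore connectedness, since at the end we can pass to a
component.

The number of ordered pairs of distinct ports in a common class is
$12$ for the whole partition, $4$ for $\pm$, and $0$ for the discrete
one. Hence there is $\nu<1$, independent of $N$, such that for every
subcritical $P$ the total number of such pairs is at most $\nu N$. Fix
$\theta\in(\nu,1)$.

A \emph{chain} of length $k\geq1$ consists of a subcritical probe and
a sequence $a_1,b_1,\ldots,a_k,b_k$ of distinct ports, in which
$a_i,b_i$ lie in a common class and $b_i$ is matched with $a_{i+1}$
for $i<k$. It is \emph{closed} if also $b_k$ is matched with $a_1$.
Put $k_0=\lceil\sqrt N\rceil$ and let $k\leq k_0$. Any $j\leq k$ given
disjoint pairs are matched with probability at most $(N-2k_0)^{-j}$.
For large $N$ we have $\nu N/(N-2k_0)\leq\theta$. So the expected
number of chains of length $k$ is at most $pN\theta^k$, and that of
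closed chains is at most $p\theta^k$.

Put $C=4p/(1-\theta)$. By Markov's inequality, for large $N$ there is
a matching with no chain of length $k_0$, with at most $CN$ chains,
and with at most $C$ closed chains. We fix it and repair it.

Each cycle in some $\Theta(P)$ gives a closed chain. Hence there is a
set $E_0$ of at most $C$ edges meeting all these cycles. Call two
edges \emph{related} if they lie in the same component of some
$\Theta(P)$. Any two distinct edges in a component are joined by a
chain, whose first and last ports determine them. So each component
has at most $\sqrt{CN}+1$ edges, and each edge is related to at most
$p(\sqrt{CN}+1)$ edges. There are $N/2$ edges in total. Thus for large
$N$ we can choose greedily a set $E_1$ of $|E_0|$ edges which are
unrelated to each other and to the edges of $E_0$.

Cut all edges of $E_0\cup E_1$, and match the ports freed from $E_0$
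with the ports freed from $E_1$. Let $P$ be subcritical. After the
cutting, $\Theta(P)$ is a forest. The component that contained a given
edge of $E_1$ contained no other cut edge, so it was a tree. It has
fallen into two trees, each with exactly one free port. Every new edge
attaches one of these trees by its only free port, so no cycle is
created.
\end{proof}

\section{Proof of the main theorem}
\label{s:proof}

We return to the notation of Section~\ref{s:standard}. Take one type,
called a \emph{saddle}, for each wall system $H$, and $t$ further
types, called \emph{junctions}. We need two families of probes.

For nontrivial $g\in G_1$, the probe $P_g$ assigns the whole partition
to the junctions. To the saddle $H$ it assigns
\begin{itemize}
\item the whole partition, if $g$ stabilises a hyperplane of $H$;
\item the partition $\pm$, if $g$ stabilises no hyperplane of $H$ but
stabilises a chamber with sign $\pm$;
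\item the discrete partition otherwise.
\end{itemize}
In the second case the chamber is unique, since an element stabilising
two chambers stabilises the hyperplanes between them. Note that $P_g$
depends only on the conjugacy class of $g$ in $G_1$.

In case (b), for a vertex $x$ of $\X^\circ$, the probe $P_x$ assigns
the discrete partition to the junctions. To the saddle $H$ it assigns
the whole partition if $B_x$ meets a hyperplane of $H$, and otherwise
the sign of the chamber containing $B_x$.

By Lemma~\ref{counting} and the choice of $t$, all these probes are
subcritical. Let $\Theta$ be the pattern given by
Proposition~\ref{pattern}.

\medskip
We now define $X'$. For each port of $\Theta$ take a copy of
$M\times[0,1]$, called a \emph{collar}, with \emph{bottom}
$M\times\{0\}$ and \emph{top} $M\times\{1\}$. All identifications
below are by the identity in the coordinate $M$.
\begin{itemize}
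\item For each edge of $\Theta$, identify the tops of its two collars.
\item At a saddle vertex of type $H$, glue the bottoms of the collars
with the same label $i$ along $M_H^+$, and the bottoms of the collars
with the same label $j$ along $M_H^-$. Thus all four are glued along
$M_H^0$.
\item At a junction vertex, identify the bottoms of the collars with
the same label $i$. This gives two copies of $M$, called
\emph{junction levels}. Join them by one more copy of $M\times[0,1]$,
whose middle is declared to be a bridge.
\end{itemize}
Let $\pi\colon X'\to M$ be the projection. The remaining bridge edges
of $X'$ are the edges projecting to bridge edges of $M$.

As an illustration, suppose that $X$ is a circle without bridges. Then
$M_H^0$ is a finite set, and the four collars at a saddle form a
double cover of an annulus branched over this set. So $X'$ is a closed
surface of negative Euler characteristic.

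\begin{lemma}
\label{links}
The complex $X'$ is standard of dimension $d+1$. In case (a) it has no
bridges.
\end{lemma}

\begin{proof}
Let $v$ be a vertex of $X'$ and let $L$ be the link of $\pi(v)$ in
$M$. If $v$ lies in a junction level, its link is the join of $L$ with
a triple. If $v$ lies in a top, or in a bottom at a saddle $H$ with
$\pi(v)\notin M_H^0$, its link is the join of $L$ with a pair.

In the remaining case $\pi(v)\in M^0_H$, and $L=L_0*\{e^+,e^-\}$.
Here $L_0$ is the link in $M_H^0$, and $e^\pm$ is the edge pointing
into $M_H^\pm$. At $v$ there are two copies $e_0^+,e_1^+$ of $e^+$,
two copies $e_0^-,e_1^-$ of $e^-$, and four vertical edges $a_{ij}$.
Among these, $a_{ij}$ spans squares exactly with $e_i^+$ and $e_j^-$.
Hence the link of $v$ is the join of $L_0$ with an octagon.
\end{proof}

The complex $X'$ is a graph of spaces over $\Theta$ whose edge spaces
are the tops. The vertex space at a junction is the product of $M$
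with a tree. We next study the vertex space $S$ at a saddle $H$, which
is the union of four collars. The links above show that $S$ is
non-positively curved, and that collars and tops are locally convex in
it. The homomorphism $\pi_*$ maps the fundamental group of each top
isomorphically onto $G_1$.

\begin{lemma}
\label{saddle}
\begin{enumerate}[(i)]
\item The group $\pi_1S$ is hyperbolic.
\item Suppose that a nontrivial $g\in\pi_1S$ stabilises two distinct
lifted collars in $\widetilde S$. Then their ports are distinct, and
lie in the same class of the partition which $P_{\pi_*(g)}$ assigns to
$H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $S$ deformation retracts to the union of the bottoms. This
union is a graph of spaces, whose vertex spaces are the components of
$M^0_H$ and two copies of each component of $M_H^\pm$. Let $T$ be its
Bass--Serre tree. It is bipartite. Its \emph{chamber vertices} are
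copies of chambers of $H$, and its \emph{wall vertices}, of valence
four, are copies of hyperplanes of $H$. The map $\pi_*$ identifies the
vertex and edge groups with the stabilisers in $G_1$ of chambers and
hyperplanes. These act cocompactly on convex subcomplexes of
$\X^\circ$, so they are quasiconvex.

The two ends of a segment of length two centred at a chamber vertex
correspond to distinct hyperplanes of $H$. By
Lemma~\ref{counting}(i), no nontrivial element fixes such a segment.
Every segment of length three contains one, so (i) follows from
Theorem~\ref{combination}.

The bottom of a lifted collar $K$ determines a subtree $T_K\subset T$,
which contains all the neighbours of each of its chamber vertices. A
wall vertex lies in exactly four such subtrees, one for each port. A
chamber vertex with sign $\pm$ lies in exactly two, whose ports form a
class of the partition $\pm$. At each adjacent wall vertex these two
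subtrees continue into different chamber vertices.

Let $g$ stabilise $K\neq K'$. If $T_K$ and $T_{K'}$ are disjoint, then
$g$ fixes the shortest segment joining them. Its ends are distinct
wall vertices, so it contains a segment of length two centred at a
chamber vertex. This is impossible. Hence $T_K\cap T_{K'}$ is either a
single wall vertex or the star of a chamber vertex, and in both cases
the ports are distinct. In the first case $\pi_*(g)$ stabilises a
hyperplane of $H$, so the partition is whole. In the second case
$\pi_*(g)$ stabilises a chamber, so the partition is whole or given by
the sign of that chamber. In either case the two ports lie in one
class.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{step}]
We first show that $\pi_1X'$ is hyperbolic, by applying
Theorem~\ref{combination} to the splitting over $\Theta$. The vertex
groups are hyperbolic by Lemma~\ref{saddle}(i). The edge groups are
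quasiconvex in them, since the tops are locally convex.

Suppose that a nontrivial $g$ fixes a segment in the Bass--Serre tree.
Since $g$ lies in an edge group, $\pi_*(g)$ is nontrivial. At each
interior vertex the segment enters and leaves through distinct ports
lying in one class of $P_{\pi_*(g)}$. At a saddle this is
Lemma~\ref{saddle}(ii). At a junction it holds because the universal
cover of the vertex space has just one top for each port, and the
partition is whole. Thus the segment projects to a path without
backtracking in the forest $\Theta(P_{\pi_*(g)})$. Its length is
therefore at most the number of edges of $\Theta$. Hence $\pi_1X'$ is
hyperbolic, and with Lemma~\ref{links} this proves (a).

It remains to show that in case (b) the complex $X'$ is filling. Its
exits are the edges projecting to exits of $M$ and the vertical edges
leaving junction levels. Let $\gamma$ be a path without exits in
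$\X'$. Its projection to $\X^\circ$ has no exits, so it lies in
$B=B_x$, where $x$ is the projection of the initial vertex. Once
$\gamma$ reaches a lifted junction level, it stays there. Such a level
projects isomorphically to $\X^\circ$, so this final part of $\gamma$
has bounded diameter. Let $\gamma_1$ be the preceding part.

Take a copy of $B\times[0,1]$ for each port. Glue these copies along
the edges of $\Theta$ and at the saddles as in the definition of $X'$,
but glue nothing at the junctions. The resulting complex $E$ has a
bounded number of cubes and maps to $X'$. The image of $\gamma_1$ in
$X'$ lifts to $E$.

Consider the four copies at a saddle $H$. If $B$ meets no hyperplane
of $H$, they form two copies of the product of $B$ with an interval.
Otherwise $B$ meets exactly one hyperplane $h\in H$, by
Lemma~\ref{counting}(iii). The intersections of $B$ with $h$ and with
its two closed half-spaces are convex, so the four copies form one
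contractible space. Hence $E$ is a graph of contractible spaces over
the forest $\Theta(P_x)$, and its components are simply connected. It
follows that $\gamma_1$, and likewise each of its subpaths, is
homotopic relative to its endpoints to a path of bounded length.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
A circle is standard of dimension $1$, has no bridges, and has
hyperbolic fundamental group. Apply Proposition~\ref{step}(a)
repeatedly. In this case there are no junctions, so $X'$ is a union of
collars.
\end{proof}

\section{Universality}
\label{s:universality}

In this section we prove Theorem~\ref{nobeling}. The graph with two
vertices joined by three edges, one of which is a bridge, is standard
and filling. By Proposition~\ref{step}(b) there is a filling standard
complex $X$ of dimension $n+1$ such that $G=\pi_1X$ is hyperbolic.

Let $Z$ be the $\mathrm{CAT}(0)$ cube complex obtained from $\X$ by
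collapsing all ordinary hyperplanes (the restriction quotient of
\cite{CS}). The group $G$ acts on $Z$ cocompactly. The vertices of $Z$
are the lifts of the sheets, which are convex in $\X$. So the vertex
stabilisers are as required.

Fix a vertex $o$ of $\X$. The combinatorial distance in $Z$ counts
separating bridges, so Theorem~\ref{quotient} applies to the
$1$--skeleta. Hence $Z$ is hyperbolic, and $\partial Z$ is
homeomorphic to the set $\NN\subset\partial\X$ of the endpoints of
those combinatorial geodesic rays from $o$ that cross infinitely many
bridges. Asymptotic rays stay at bounded distance from each other, so
this condition depends only on the endpoint. Let $\Gamma_k$ be the
compact set of endpoints of the combinatorial geodesic rays from $o$
crossing at most $k$ bridges. Then
$\NN=\partial\X\setminus\bigcup_k\Gamma_k$, so $\NN$ is Polish. We
verify the other hypotheses of Theorem~\ref{characterisation}.

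For small $\varepsilon>0$, rescaling the length element of $\X$ by
$e^{-\varepsilon d(o,\cdot)}$ gives a metric $\rho$ whose completion
is $\X\cup\partial\X$ \cite[Chapter 4]{BHK}. By hyperbolicity, there
is $C$ such that each convex set at distance at least $s$ from $o$ has
$\rho$--diameter at most $Ce^{-\varepsilon s}$. We write $r_\xi$ for
the $\mathrm{CAT}(0)$ ray from $o$ to $\xi\in\partial\X$.

The \emph{height} of a vertex is its combinatorial distance from $o$.
An edge at a vertex $v$ is \emph{ascending} or \emph{descending}
according to the height of its other end. The descending edges at $v$
span a cube, and each cube has a unique lowest vertex.

\begin{defin}
For a set $\F$ of hyperplanes, let $Y_\F$ be the subcomplex spanned by
the vertices not separated from $o$ by any member of $\F$. We call
$\F$ \emph{admissible} if, at each vertex, the ascending edges dual to
$\F$ all belong to triples, and each triple contains an ascending edge
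not dual to $\F$.
\end{defin}

Each point of the limit set $\partial Y_\F$ is the endpoint of a
combinatorial geodesic ray from $o$ crossing no member of $\F$.

We use two kinds of admissible sets. First, any set of bridges is
admissible, since at most one of the two ordinary edges of a triple is
descending. Second, call a hyperplane \emph{straight} if it is one of
the two ordinary hyperplanes of a switch and $o$ lies in the wing of
the other one. Any set of straight hyperplanes is admissible. Indeed,
by Lemma~\ref{switch}(i), an ascending edge dual to a straight
hyperplane lies in a triple whose other ordinary edge is descending.
The bridge edge of that triple is then ascending.

The next lemma is Morse theory in the style of \cite{BB}. Dymara and
Osajda \cite{DO} extend maps outwards in a similar way in right-angled
buildings.

\begin{lemma}
\label{push}
There is a continuous decreasing function $\delta$, with
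$\delta(s)\to0$ as $s\to\infty$, having the following property. Let
$\F$ be admissible and put $Y=Y_\F$. Let $Q$ be a compact metric space
of dimension at most $n$, and let $f\colon Q\to Y\cup\partial Y$ be
continuous. Then there is a continuous $f'\colon Q\to\partial Y$ which
agrees with $f$ on $f^{-1}(\partial Y)$ and elsewhere satisfies
$$\rho(f(z),f'(z))\leq\delta\big(d(o,f(z))\big).$$
\end{lemma}

\begin{proof}
Let $Y_k$ be the subcomplex of $Y$ spanned by the vertices of height
at least $k$. For a vertex $v\in Y$ of height $k$, let $C_v$ be the
union of the cubes of $Y$ with lowest vertex $v$, and put $L_v=C_v\cap
Y_{k+1}$. Then $Y_k\setminus Y_{k+1}$ is the disjoint union of the
finitely many sets $C_v\setminus L_v$, which are open in $Y_k$.

The complex $L_v$ is homeomorphic to the subcomplex of the link of $v$
spanned by the ascending edges not dual to $\F$. This subcomplex is a
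join. Each pair and each triple contributes a nonempty set, and each
octagon contributes an octagon or an arc. Since the ranks add up to
$n+1$, the complex $L_v$ is $(n-1)$--connected.

Put $f_0=f$ and suppose that $f_k\colon Q\to Y_k\cup\partial Y$ is
defined. For each $v$ of height $k$, use (Extension) to extend the
restriction of $f_k$ to $f_k^{-1}(L_v)$ to a map $f_k^{-1}(C_v)\to
L_v$. Replacing $f_k$ by these extensions, we obtain $f_{k+1}\colon
Q\to Y_{k+1}\cup\partial Y$.

The $\rho$--diameters of the $C_v$ decay exponentially in $k$. Hence
the maps $f_k$ converge uniformly to a map $f'\colon Q\to\partial Y$.
A point is not moved until $k$ reaches the height of the lowest vertex
of the smallest cube containing it. Summing the tail of a geometric
series gives $\delta$.
\end{proof}

\begin{lemma}
\label{connected}
The space $\partial\X$ is $(n-1)$--connected and $LC^{n-1}$, and has
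dimension $n$.
\end{lemma}

\begin{proof}
Let $f\colon S^k\to\partial\X$, where $k<n$. Cone $f$ off to $o$ along
the rays $r_{f(z)}$, and apply Lemma~\ref{push} with $\F=\emptyset$.
This shows that $f$ is null-homotopic.

Now fix $\xi\in\partial\X$ and a large $s$. If the image of $f$ is
close enough to $\xi$, then all points $r_{f(z)}(s)$ lie in the unit
ball about $r_\xi(s)$. Follow the rays only down to radius $s$, and
contract inside this ball. The resulting disc is $\rho$--close to
$\xi$ and far from $o$. By Lemma~\ref{push} we obtain a small disc in
$\partial\X$ bounded by $f$.

The group $G$ has cohomological dimension $n+1$, since $X$ is
aspherical of dimension $n+1$ and $G$ contains the fundamental group
of a sheet. By \cite{BM}, the dimension of $\partial\X$ is $n$.
\end{proof}

\begin{lemma}
\label{approximate}
Let $Q$ be a compact metric space of dimension at most $n$, and let
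$Q_0\subset Q$ be closed. Any map $f\colon Q\to\partial\X$ with
$f(Q_0)\subset\NN$ can be uniformly approximated by maps into $\NN$
that agree with $f$ on $Q_0$.
\end{lemma}

\begin{proof}
Suppose first that $Q_0$ is empty. For large $s$, the map $z\mapsto
r_{f(z)}(s)$ is close to $f$, and its image lies in a finite
subcomplex. Let $\F$ consist of all straight hyperplanes, except for
the finitely many that separate $o$ from a vertex of this subcomplex.
Lemma~\ref{push} gives a map into $\partial Y_\F$ close to $f$. So it
suffices to show that $\partial Y_\F\subset\NN$.

Suppose that a combinatorial geodesic ray from $o$ in $Y_\F$ crosses
only finitely many bridges. Since $X$ is filling, the ray contains
infinitely many ordinary exits. Each of them enters a wing of a
switch, and these switches are distinct, since the ray never leaves
that wing. There are three possibilities for the position of $o$.
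\begin{itemize}
\item It lies in no wing. Then by Lemma~\ref{switch}(i) the switch is
dual to a triple at $o$.
\item It lies in the wing of the bridge. Then the ray crosses this
bridge, which belongs to only two switches.
\item It lies in the other ordinary wing. Then the exit is dual to a
straight hyperplane outside $\F$.
\end{itemize}
Each possibility occurs finitely often, which is a contradiction.

In general, consider the complete metric space of maps
$Q\to\partial\X$ agreeing with $f$ on $Q_0$. The maps missing
$\Gamma_k$ form an open subset, and by Baire's theorem it suffices to
show that it is dense. Given a map $F$ in this space, let $K$ be a
closed neighbourhood of $F^{-1}(\Gamma_k)$ disjoint from $Q_0$.
Approximate $F|_K$ by a map into $\NN$, using the first case. By
Lemma~\ref{connected} and (Close extension), this map and $F|_{Q_0}$
have a common extension as close to $F$ as we wish. Since
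$F(Q\setminus\mathrm{int}\,K)$ is at positive distance from
$\Gamma_k$, a sufficiently close extension misses $\Gamma_k$.
\end{proof}

By Lemmas~\ref{connected} and~\ref{approximate}, the space $\NN$ is
$(n-1)$--connected and $LC^{n-1}$, and has dimension at most $n$. By
Lemma~\ref{approximate}, the identity of the compact space
$\partial\X$ is a uniform limit of maps into $\NN$. So if $\NN$ had
dimension less than $n$, then so would $\partial\X$. Hence $\NN$ has
dimension $n$.

To complete the proof of Theorem~\ref{nobeling} we need the following,
which we prove by the attracting grid argument of \cite[Section
6]{HP}.

\begin{prop}
The space $\NN$ has the locally finite $n$--discs property.
\end{prop}

\begin{proof}
Let $f_i\colon I^n\to\NN$ and $\mathcal U$ be given. Choose a
continuous function $\eta\colon\NN\to(0,1]$ such that for each $\xi$
the closed $\rho$--ball in $\NN$ of radius $3\eta(\xi)$ about $\xi$
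lies in a member of $\mathcal U$. Then choose a continuous function
$s\colon\NN\to[0,\infty)$ so large that the point
$p(\xi)=r_\xi(s(\xi))$ satisfies
$$\rho(p(\xi),\xi)\leq\eta(\xi)\quad\text{and}\quad
\delta(s(\xi))\leq\eta(\xi).$$
Let $V$ be the set of vertices of all cubes meeting $p(\NN)$. Let $\F$
be the set of bridges which separate no vertex of $V$ from $o$. Then
$\F$ is admissible and $p(\NN)\subset Y_\F$. Our attracting grid is
the compact set $\Gamma=\partial Y_\F$.

\medskip\noindent\textbf{Claim.} The grid $\Gamma$ is disjoint from
$\NN$.

\medskip
Suppose that $\xi\in\Gamma\cap\NN$. Then a combinatorial geodesic ray
from $o$ to $\xi$ crosses infinitely many bridges $h_1,h_2,\ldots$
outside $\F$. The half-space beyond $h_j$ contains a vertex of a cube
containing some $p(\xi_j)$. These half-spaces are convex, their
distances from $o$ tend to infinity, and their closures contain $\xi$.
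Hence $p(\xi_j)\to\xi$. This implies $s(\xi_j)\to\infty$, and so
$\xi_j\to\xi$. But this contradicts the continuity of $s$ at $\xi$,
and the claim follows.

\medskip
Lemma~\ref{push} applied to $p\circ f_i$ gives a map $f_i'\colon
I^n\to\Gamma$ with $\rho(f_i(z),f_i'(z))\leq2\eta(f_i(z))$ for all
$z$. By Lemma~\ref{approximate} there is $g_i\colon I^n\to\NN$ whose
distance from $f_i'$ is smaller than both $1/i$ and the minimum of
$\eta\circ f_i$. By the choice of $\eta$, the maps $g_i$ satisfy
(Approximation). The image of $g_i$ lies in the $1/i$--neighbourhood
of $\Gamma$, and by the claim each point of $\NN$ is at positive
distance from $\Gamma$. This gives (Local finiteness).
\end{proof}

\end{document}
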